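\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\title{Separating elements of free groups in small symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\maketitle

\begin{abstract}
We prove that every nontrivial word of length $n$ in the free group of rank two survives in a symmetric group of degree $n^{2/3+o(1)}$. Equivalently, every law for $\Sym(m)$ has length at least $m^{3/2-o(1)}$. To our knowledge, only linear bounds were previously available. For words containing no large powers we obtain degree $n^{1/2+o(1)}$. The proof sends many different parts of a word through one random Schreier graph. It rests on an estimate for the returns of a path in such a graph, which remains effective when the length of the path is almost the number of vertices.
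\end{abstract}

\section{Introduction}

A group is residually finite when each of its nontrivial elements acts nontrivially on some finite set. Let $F$ be the free group with basis $\{a,b\}$. For $1\neq w\in F$, let $D(w)$ be the least $m$ such that some homomorphism $F\to\Sym(m)$ does not kill $w$. This is also the least index of a subgroup omitting $w$. The \emph{divisibility function} $\mathcal{D}_F(n)$ is the maximum of $D(w)$ over nontrivial words of length at most $n$. It belongs to the same quantitative theory of finite approximation as residual finiteness growth and LEF growth \cite{Bou,BouMcR,BradLEF,BradSpec}.

Bradford's groups of prescribed LEF growth \cite{BradLEF} are built from finite models of actions of $F$. These models are made by cutting off a Schreier graph and completing the resulting partial permutations. Applied to the path spelling a single word, this classical procedure uses one point for each letter, and shows that $\mathcal{D}_F(n)\leq n+1$. It has been an open problem whether the order of magnitude of that bound can be improved. We improve it by a power of $n$.

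\subsection*{Statement of results}

\begin{thm}\label{MainThm}
There is an absolute constant $C$ such that for all $n\geq 2$,
\[
\mathcal{D}_F(n)\leq n^{2/3}\,2^{C\sqrt{\log n}}.
\]
\end{thm}

A \emph{law} for a group is a nontrivial reduced word which takes the value $1$ under every substitution of elements of the group. Thus $w\in F$ is a law for $\Sym(m)$ exactly when $D(w)>m$.

\begin{coroll}\label{LawCoroll}
There is an absolute constant $C$ such that for $m\geq 2$, every law for $\Sym(m)$, in any number of variables, has length at least $m^{3/2}\,2^{-C\sqrt{\log m}}$.
\end{coroll}

By taking disjoint unions of actions, Theorem \ref{MainThm} also shows that any boundedly many elements of the ball of radius $n$ in $F$ embed locally in a symmetric group of degree $n^{2/3+o(1)}$. The whole ball has more than $3^n$ elements, so requires degree at least a constant times $n/\log n$.

We can do better when the word has little periodicity.

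\begin{thm}\label{PowerFreeThm}
There is an absolute constant $C$ with the following property. Let $2\leq k\leq n$, and let $w\in F$ be a reduced word of length $n$ with no subword $v^k$, $v$ nonempty. Then
\[
D(w)\leq (kn)^{1/2}\,2^{C(\log n)^{3/4}}.
\]
\end{thm}

Our probabilistic input has the following consequence, in which the bound does not depend on the degree.

\begin{thm}\label{FixThm}
There is an absolute constant $C$ with the following property. Let $w$ be a reduced word of length $n\geq 2$, evaluated at independent uniformly random elements of $\Sym(m)$. Then the expected number of fixed points of the resulting permutation is at most $n\,2^{C\sqrt{\log n}}$.
\end{thm}

\subsection*{Background and methods}

Bogopolski asked whether $\mathcal{D}_F(n)=O(\log n)$ \cite[Problem 15.35]{Kour}. This is false \cite{BouMcR,GimVya}. Indeed Kozma and Thom \cite{KozTho} found laws for $\Sym(m)$ of length $\exp(O((\log m)^4\log\log m))$, so that $\mathcal{D}_F$ outgrows every power of the logarithm. See \cite{BradTho} for the corresponding problem about normal subgroups.

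In the other direction, the best bound of which we are aware is Buskin's $\mathcal{D}_F(n)\leq n/2+2$ \cite{Bus}, which says that laws for $\Sym(m)$ have length at least $2m-O(1)$. Robson \cite{Rob96} obtained $O(n^{1/2})$ for the special words $uv^{-1}$ with $u$ and $v$ positive. For random permutations, the exposure argument of Broder and Shamir \cite{BroSha} gives $O(n^2)$ in the setting of Theorem \ref{FixThm}, which is informative only for $n=O(m^{1/2})$; compare \cite{Ebe}.

To bound $D(w)$ we look for a small folded graph, in the sense of Stallings \cite{Sta}, in which $w$ labels a path that is not closed. Take a random Schreier graph on $m$ vertices and cut four of its edges. We call this a \emph{trap}. Kac's recurrence theorem \cite{Kac} suggests that a path entering through a cut edge stays inside for about $m$ steps, so one use of a trap saves nothing. The saving comes from using the same trap for many subwords of $w$. We can tell them apart on entry and exit, by attaching trees at the cut edges, provided that they are preceded by different words and followed by different words.

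There are two difficulties. First, paths must be shown to stay in the trap for much longer than $m^{1/2}$ steps. We prove this by a recursion based on switching two edges, a device familiar from random regular graphs \cite{Wor}. Second, a periodic subword does not offer enough different surroundings. As in Robson's work on automata \cite{Rob89}, we treat periodic and nonperiodic subwords separately. The periodic subwords which survive our construction are wound around short cycles, and a ping-pong argument shows that the path does not close.

Section \ref{PrelimSect} collects facts about graphs and periodic words. Section \ref{RandomSect} contains the probabilistic estimate and Theorem \ref{FixThm}. Traps are introduced in Section \ref{TrapSect}, which ends with Theorem \ref{PowerFreeThm}. Theorem \ref{MainThm} and Corollary \ref{LawCoroll} occupy Section \ref{GeneralSect}.

\subsection*{Basic notation and terminology}

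Logarithms are to base $2$. Words are reduced, and subwords consist of consecutive letters. The edges of a graph are directed and labelled by generators. A path may cross an edge backwards, in which case it reads the inverse of the label. The \emph{Schreier graph} of a right action has an edge labelled $s$ from $x$ to $xs$, for each point $x$ and generator $s$. We do not require it to be connected.

\section{Preliminaries}\label{PrelimSect}

\subsection{Folded graphs}

A graph is \emph{folded} if each vertex has at most one incoming and at most one outgoing edge with any given label. A path in a folded graph is determined by its label and its initial vertex.

\begin{defn}
A \emph{witness} for $w\in F$ is a finite folded graph, together with a path $\omega$ labelled $w$ whose endpoints are distinct. An \emph{arc} in a witness is a simple path whose interior vertices have degree two and are not endpoints of $\omega$.
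\end{defn}

The simplest witness is a line segment labelled $w$.

\begin{lem}\label{WitnessLem}
If $w$ has a witness with $N$ edges, then $D(w)\leq N+1$.
\end{lem}

\begin{proof}
The component containing $\omega$ has at most $N+1$ vertices. Each generator defines a partial injection of these vertices, which we extend to a permutation. Then $w$ moves the initial vertex of $\omega$.
\end{proof}

\subsection{Periodic words}

Fix an integer $P\geq 1$. Call a finite or bi-infinite word \emph{periodic} if it has a period at most $P$. The theorem of Fine and Wilf \cite{FinWil} states that a word with periods $p$ and $q$, and of length at least $p+q$, has period $\gcd(p,q)$.

\begin{lem}\label{PeriodLem}
\begin{itemize}
\item[(i)] A periodic word of length at least $2P$ has a unique bi-infinite periodic extension. Hence if two periodic subwords of a word overlap in at least $2P$ letters, their union is periodic.
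\item[(ii)] A word of length at least $2P+1$ is periodic if all its subwords of length $2P+1$ are periodic.
\item[(iii)] No bi-infinite word is a shift of its inverse.
\end{itemize}
\end{lem}

\begin{proof}
In (i), repeating a period gives an extension, which is reduced because each pair of adjacent letters occurs in the original word. If two extensions have periods $p,q\leq P$, then by Fine and Wilf both have period $\gcd(p,q)$, so they agree. Repeated use of (i) gives (ii). If (iii) failed, a reflection of the line would carry each letter to its inverse. At the centre of the reflection there would be either a cancelling pair or a letter equal to its own inverse.
\end{proof}

\section{Paths in random Schreier graphs}\label{RandomSect}

In this section we allow any finite set of generators. Assign them independent uniformly random elements of $\Sym(m)$, and let $\sigma$ be the resulting Schreier graph. Given a word $u$, start at an independent uniformly random vertex and follow the path labelled $u$. Let $d(\ell)/m$ be the maximum, over words $u$ of length $\ell+1$, of the probability that this path crosses its first edge more than once (in either direction).

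The function $d$ is nondecreasing and $d(0)=0$. Also $d(1)\leq 1$, since a reduced path of length two can repeat an edge only if that edge is a loop.

\begin{thm}\label{ReturnThm}
Let $t\geq 1$ be an integer and $K=2^t$. Then $d(\ell)\leq 3K^3\ell$ for all $1\leq\ell\leq K^t$.
\end{thm}

The theorem follows from an asymmetric recursion.

\begin{lem}\label{SwitchLem}
For $i\geq 1$ and $j\geq 0$ we have $d(i+j)\leq 2d(i)+d(j)+2(i+j)$.
\end{lem}

\begin{proof}
Let $u=u_0u_1\cdots u_{i+j}$. Inverting a generator does not change the distribution of $\sigma$, so we may assume that $u_i$ is a generator $a$. Choose $\sigma$ and two vertices $x,y$, independently and uniformly. Let $e$ be the $a$-edge leaving $x$, and $e'$ the $a$-edge entering $y$. Let $\gamma$ be the path labelled $u_0\cdots u_{i-1}$ ending at $x$, and $\gamma'$ the path labelled $u_{i+1}\cdots u_{i+j}$ starting at $y$.

Form $\sigma'$ by exchanging the terminal vertices of $e$ and $e'$. If $y'$ is the terminal vertex of $e$ in $\sigma$, then $(\sigma,x,y)\mapsto(\sigma',x,y')$ is an involution. Hence $(\sigma',x)$ is uniformly distributed. Let $\eta$ be the path labelled $u$ in $\sigma'$ which is at $x$ after $i$ steps. Its initial vertex is uniform and independent of $\sigma'$, so it suffices to bound the probability that $\eta$ repeats its first edge.

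Consider the following events in $\sigma$.
\begin{itemize}
\item[(1)] $\gamma$ repeats its first edge. This has probability at most $d(i)/m$.
\item[(2)] $\gamma$ crosses $e$. Then the reverse of $\gamma e$ repeats its first edge, so the probability is at most $d(i)/m$.
\item[(3)] $\gamma'$ crosses $e'$. Then $e'\gamma'$ repeats its first edge, so the probability is at most $d(j)/m$.
\item[(4)] $\gamma$ crosses $e'$. Given $\sigma$ and $x$, the edge $e'$ is a uniformly random $a$-edge, so the probability is at most $i/m$.
\item[(5)] $\gamma'$ crosses $e$ or the first edge of $\gamma$. Given $\sigma$ and $y$, each of these is uniform among the edges with its label, so the probability is at most $2j/m$.
\end{itemize}
If none occurs, then $\gamma$ and $\gamma'$ are unaffected by the exchange. So $\eta$ consists of $\gamma$, the $a$-edge from $x$ to $y$, and $\gamma'$, and it crosses its first edge just once. Adding the five bounds proves the lemma.
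\end{proof}

\begin{proof}[Proof of Theorem \ref{ReturnThm}]
Apply Lemma \ref{SwitchLem} with $j=0,i,\ldots,(K-1)i$ and sum, to obtain
\[
d(Ki)\leq 2Kd(i)+2K^2i.
\]
Thus $g_s=d(K^s)/K^s$ satisfies $g_0\leq 1$ and $g_{s+1}+2K\leq 2(g_s+2K)$. For $s\leq t$ this gives $g_s\leq 2^s(1+2K)\leq 3K^2$. If $s\geq 0$ is minimal with $\ell\leq K^s$, then $d(\ell)\leq 3K^2K^s\leq 3K^3\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FixThm}]
Let $c$ be a new generator. The path labelled $cwc^{-1}$ from $x$ repeats its first edge exactly when $w$ fixes $xc$. So the expected number of fixed points is at most $d(n+1)$. Apply Theorem \ref{ReturnThm} with $t=\lceil\sqrt{\log(n+1)}\,\rceil$.
\end{proof}

\section{Traps and bundles}\label{TrapSect}

We return to the generators $a,b$. For the rest of the paper we assume, as we may, that $n\geq 16$, and put
\[
t=\big\lceil\sqrt{\log n}\,\big\rceil,\qquad K=2^t.
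\]
Then $K\geq 4$ and $K^t\geq n$. We write $A\lesssim B$ if $A\leq K^CB$ for an absolute constant $C$. In particular $\log n\lesssim 1$.

\begin{defn}
A \emph{trap} of \emph{size} $m$ is a Schreier graph of $F$ on $m$ vertices with four distinct chosen edges: two \emph{entrances}, labelled $a$ and $b$, and two \emph{exits}, labelled $a$ and $b$. A \emph{passage} is a path whose first edge is an entrance, whose last edge is an exit, and which crosses no chosen edge in between. The first and last edges may be crossed in either direction.
\end{defn}

\begin{rmrk}\label{MatchRmrk}
\normalfont
Fix a trap and a word $u_1\cdots u_r$. For each $i$ there is at most one $j$ such that $u_i\cdots u_j$ labels a passage, because $u_i$ determines the entrance and its direction, and hence the whole path. In the same way $j$ determines $i$.
\end{rmrk}

Next we describe the words which will distinguish different uses of one trap. Fix an integer $R\geq 1$ and a set of words of length $R$, closed under inversion, whose members we call \emph{markers}. A \emph{key} is a word which ends in a marker and contains no other occurrence of a marker. No key is a proper prefix of another.

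\begin{defn}
A \emph{piece} of the word $u_1\cdots u_r$, for a given trap, is a subword $u_{i'}\cdots u_{j'}$ together with indices $i'\leq i<j\leq j'$, such that $u_i\cdots u_j$ labels a passage and the words
\[
(u_{i'}\cdots u_i)^{-1}\quad\text{and}\quad u_j\cdots u_{j'}
\]
are keys. They are the \emph{left key} and the \emph{right key} of the piece.

A \emph{bundle} is a trap with a set of pieces for it, whose left keys are distinct and whose right keys are distinct. Its \emph{size} is that of the trap.

A \emph{bundling} of a family $\mathcal{U}$ of words is a collection of bundles whose pieces lie in the words of $\mathcal{U}$, and are separated by at least $R$ letters from each other and from the ends of those words. The maximal subwords left when the pieces are removed are the \emph{gaps}.
\end{defn}

\begin{propn}\label{BundleProp}
Let $\mathcal{U}$ be a family of $M$ words, each of length at most $\ell$, and of total length at most $n$. Suppose that each key occurs at most $\mu$ times in total in these words and their inverses. Then $\mathcal{U}$ has a bundling such that:
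\begin{itemize}
\item[(i)] there are at most $KM$ pieces;
\item[(ii)] the sum of the sizes of the bundles is $\lesssim\mu+\ell$;
\item[(iii)] the keys in a bundle of size $m$ have length at most $R+m$;
\item[(iv)] all but at most $2R+K+1$ letters of each gap lie in two subwords which contain no marker.
\end{itemize}
\end{propn}

For the proof we need a supply of passages.

\begin{lem}\label{PassageLem}
Let $1\leq L\leq K^t$ and $m=24K^3L$. Any word whose length lies between $2$ and $L+1$ labels a passage in a uniformly random trap of size $m$ with probability at least $1/(2m)$.
\end{lem}

\begin{proof}
First choose the Schreier graph and the entrance corresponding to the first letter. Let $\gamma$ be the path with the given label which begins by crossing that entrance. Its initial vertex is uniform and independent of the graph. By Theorem \ref{ReturnThm}, applied to the word and its inverse, with probability at least $3/4$ the first and last edges of $\gamma$ are each crossed only once.

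Condition on such a choice. The exit corresponding to the last letter is the last edge of $\gamma$ with probability at least $1/m$. Given this too, each of the two remaining chosen edges is uniform on a set of at least $m-1$ edges. Both avoid $\gamma$ with probability at least $1-2(L+1)/(m-1)\geq 3/4$. So $\gamma$ is a passage with probability at least $9/(16m)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{BundleProp}]
We maintain a family of disjoint \emph{active} subwords, in which further pieces may be placed. Initially these are the words of $\mathcal{U}$ with $R$ letters removed from each end, discarding any of which nothing remains.

If an active subword contains a marker, let $i_0$ be the position where its first marker ends, and $j_0$ the position where its last marker begins. Its \emph{span} is $j_0-i_0$. If it contains no marker, its span is $0$. We carry out stages $s=t,t-1,\ldots,2$. Before stage $s$ all spans are at most $K^s$, and afterwards they will be at most $W=K^{s-1}$.

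At stage $s$ we place one piece in each active subword $J$ of span greater than $W$. If there is none we do nothing, so we may assume $W\leq\ell$. Consider the $W^2/4$ pairs $(i,j)$ with
\[
i_0\leq i<i_0+W/2,\qquad j_0-W/2<j\leq j_0.
\]
They satisfy $1\leq j-i\leq K^s$. Reading backwards from $i$, or forwards from $j$, until a marker is first completed gives a key lying in $J$, of length at most $R+W/2$. Thus each such pair for which $u_i\cdots u_j$ labels a passage determines a piece in $J$. Call these pieces \emph{candidates}.

Take a random trap of size $m=24K^{s+3}$, and put $h=W^2/(16m)=W/(384K^4)$. By Lemma \ref{PassageLem} the expected number of candidates in $J$ is at least $2h$. By Remark \ref{MatchRmrk} there are never more than $W/2$. Hence there are at least $h$ with probability at least $2h/W=1/(192K^4)$. There are at most $n$ active subwords, so some list of $O(K^4\log n)$ traps contains, for each $J$, a trap giving at least $h$ candidates. Assign $J$ to such a trap.

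Fix one trap of the list. In each subword assigned to it, choose a candidate uniformly and independently. By Remark \ref{MatchRmrk}, an occurrence of a key is the left key of at most one candidate. So the number of chosen pieces with a given left key is a sum of independent indicator variables, of mean at most $\mu/h$. The same holds for right keys. Let
\[
q=\lceil 6\mu/h+\log(4n)\rceil.
\]
By Chernoff's bound each such sum reaches $q$ with probability at most $2^{-q}\leq 1/(4n)$. At most $2n$ sums are involved, so for some choice all are less than $q$. Each piece then shares its left or right key with fewer than $2q$ others, and greedy colouring divides the pieces into at most $2q$ bundles. The total size of the bundles created at this stage, over the whole list of traps, is
\[
O(K^4\log n)\cdot 2q\cdot m\lesssim \mu+W\leq\mu+\ell.
\]

Now remove from $J$ its piece and up to $R$ letters on either side, and declare what remains active. If the left remainder contains a marker, then its first marker still ends at $i_0$ and its last begins before $i$, so its span is less than $W$. The right remainder is similar. This completes the stage.

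The number of active subwords at most doubles at each stage, so fewer than $2^tM=KM$ pieces are created. This proves (i). Summing over fewer than $t$ stages gives (ii), and (iii) holds since $W/2\leq m$. Finally, apart from at most $2R$ letters, a gap is empty or is an active subword of span at most $K$. If this subword contains a marker, its parts strictly before $i_0$ and strictly after $j_0$ do not, and they omit at most $K+1$ letters. This proves (iv).
\end{proof}

We now explain how a bundling changes a witness. Let $G$ be a witness for $w$, and suppose we are given a bundling of the labels of some edge-disjoint arcs of $G$. Regard each piece as a subpath of its arc, and delete its edges and interior vertices. Then for each bundle do the following.
\begin{itemize}
\item[(a)] Take a new copy of the trap and delete its four chosen edges.
\item[(b)] For each piece, attach a new path labelled by its left key at the second vertex of its passage. Attach one labelled by its right key at the penultimate vertex.
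\item[(c)] Identify the common initial segments of the left keys, and separately those of the right keys.
\item[(d)] Identify the far ends of the two keys of each piece with the corresponding ends of that piece in $G$.
\end{itemize}
Step (c) makes sense because the first letter of a left key determines where it is attached, and likewise for right keys. It produces at most eight rooted trees for each bundle, one for each side and each first letter. We call these the \emph{key trees}, and the whole procedure \emph{surgery}.

\begin{lem}\label{SurgeryLem}
The result of surgery is a witness for $w$.
\end{lem}

\begin{proof}
Deleting the chosen edges vacates eight edge-ends in the trap, and the first edges of the key trees occupy distinct ones among these. The trees themselves are folded, since keys are reduced and common prefixes have been identified. The keys in a tree are distinct and none is a prefix of another, so they end at distinct leaves. The ends of the pieces are distinct vertices of $G$, and in (d) each receives an edge with the same label and direction as the one it lost. So the new graph is folded.

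As $w$ is reduced, whenever $\omega$ enters a piece it crosses the whole piece. Reroute it along the two keys and the interior of the passage. Its label and its endpoints are unchanged, and the endpoints have not been identified.
\end{proof}

\begin{coroll}\label{CompressCoroll}
Let a witness for $w$ contain $M$ edge-disjoint arcs, each of length at most $\ell$ and of total length at most $n$. Suppose every word of length $R$ occurs at most $\mu$ times in their labels and the inverses of their labels. Then surgery can replace these arcs by:
\begin{itemize}
\item[(i)] $\lesssim\mu+\ell$ edges lying in traps; and
\item[(ii)] $\lesssim M$ edge-disjoint arcs, each of length at most $R$ and of total length at most $n$, labelled by subwords of the old labels or their inverses.
\end{itemize}
\end{coroll}

\begin{proof}
Apply Proposition \ref{BundleProp} with every word of length $R$ a marker. The keys are then the words of length $R$. A key tree with $r$ leaves is a union of at most $2r$ edge-disjoint arcs, and there are at most $2KM$ leaves in all. There are at most $(K+1)M$ gaps. Each has length at most $4R+K+1$, so can be cut into at most $K+5$ arcs of length at most $R$. The keys and gaps occupy disjoint parts of the old arcs, which bounds the total length.
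\end{proof}

\begin{proof}[Proof of Theorem \ref{PowerFreeThm}]
Two occurrences in $w^{\pm1}$ of a word of length $R$ begin more than $R/k$ apart, since otherwise their union contains a $k$th power. So a subword of $w^{\pm 1}$ of length at most $\ell$, where $\ell\geq R$, contains at most $k\ell/R$ such occurrences.

Put $r=\lceil(\log n)^{1/4}\rceil$ and $Q=\lceil n^{1/r}\rceil$. Let $\ell_0=\lceil\sqrt{kn}\,\rceil$ and $\ell_{j+1}=\lceil\ell_j/Q\rceil$, so that $\ell_r=1$. Cut the segment labelled $w$ into $M_0\leq 2\sqrt{n/k}$ arcs of length at most $\ell_0$. Given $M_j$ arcs of length at most $\ell_j$, labelled by subwords of $w^{\pm1}$, apply Corollary \ref{CompressCoroll} with $R=\ell_{j+1}$ and $\mu=2kQM_j$. We obtain $M_{j+1}\lesssim M_j$ arcs of length at most $\ell_{j+1}$, and $\lesssim kQM_j+\ell_j$ further edges.

After $r$ steps the number of edges in the witness is at most
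\[
K^{O(r)}(kQM_0+\ell_0)\leq(kn)^{1/2}\,2^{O((\log n)^{3/4})}.
\]
Lemma \ref{WitnessLem} completes the proof.
\end{proof}

\section{Arbitrary words}\label{GeneralSect}

Let $w\in F$ be any word of length $n$. Put
\[
P=\lceil n^{1/3}\rceil,\qquad R=2P+1.
\]
From now on ``periodic'' refers to this value of $P$, and a path is periodic if its label is. Theorem \ref{MainThm} follows from the next two propositions. The first compresses everything except some isolated periodic paths, and the second disposes of those.

\begin{propn}\label{RunProp}
There is a witness $G$ for $w$ containing a family of $\lesssim P$ periodic arcs, called \emph{runs}, such that:
\begin{itemize}
\item[(i)] the number of edges of $G$ lying in no run is $\lesssim P^2$;
\item[(ii)] each run has length between $4R$ and $n$, and two distinct runs share fewer than $2P$ edges;
\item[(iii)] a periodic path in $G$ extending a run adds fewer than $3R$ edges at either end.
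\end{itemize}
\end{propn}

\begin{propn}\label{WindProp}
If $w$ has a witness as in Proposition \ref{RunProp}, then it has a witness with $\lesssim P^2$ edges.
\end{propn}

\begin{proof}[Proof of Proposition \ref{RunProp}]
We perform surgery twice.

\medskip
\emph{First surgery.} Let the markers be the nonperiodic words of length $R$. By Lemma \ref{PeriodLem}(ii), a word of length at least $R$ containing no marker is periodic. In particular:
\begin{equation}\label{KeyEqn}
\text{a key longer than $R$ becomes periodic when its last letter is deleted.}
\end{equation}
Two occurrences of the same marker begin more than $P$ apart. So each key occurs at most $2n/P\leq 2P^2$ times in $w$ and $w^{-1}$. Cut the segment labelled $w$ into at most $P$ arcs of length at most $P^2$, and apply Proposition \ref{BundleProp}. We obtain $\lesssim P$ pieces, in bundles of total size $\lesssim P^2$.

Before the surgery we refine the bundles. By Lemma \ref{PeriodLem}(iii) the bi-infinite periodic words, up to shift, fall into pairs of distinct mutually inverse words. Declare one in each pair positive. Call a word of length $R$ \emph{positive} if it is periodic and its extension is positive. The left and right \emph{pads} of a piece are the $R$ letters on either side of it, each read away from the piece. Split every bundle into at most four, according to whether the left pad is positive and whether the right pad is positive. The total size is still $\lesssim P^2$. Let $G_1$ be the witness obtained by surgery. In any one key tree of $G_1$, the pads at the leaves are either all positive or all not positive.

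\medskip
\emph{Second surgery.} Cut the key trees of $G_1$ at their branch vertices. This gives $\lesssim P$ arcs, each of length at most $P^2$. Discard those of length at most $2R$, and remove $R$ edges from both ends of the others. Call the resulting family $\mathcal{V}$. Its total length is at most $n$.

Suppose that a word $y$ of length $R$ occurs in an arc of $\mathcal{V}$, reading away from the root. By (\ref{KeyEqn}), the path from the root to the end of this occurrence is periodic. By Lemma \ref{PeriodLem}(i), its label is determined by $y$ and by the depth at which the occurrence begins. In a bundle of size $m$ this depth lies between $1$ and $m$, by Proposition \ref{BundleProp}(iii). So $y$ has at most $m$ such occurrences in each of the at most eight key trees of the bundle. Applying this to $y$ and $y^{-1}$ and summing over bundles, $y$ occurs $\lesssim P^2$ times in the labels of $\mathcal{V}$ and their inverses.

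Apply Corollary \ref{CompressCoroll} to $\mathcal{V}$, with the same $R$, and call the resulting witness $G$. The arcs of $\mathcal{V}$ have been replaced by $\lesssim P^2+PR\lesssim P^2$ edges.

\medskip
\emph{The runs.} Removing the pieces of the first bundling from the original segment leaves some subsegments, which we call \emph{stretches}. They are arcs of both $G_1$ and $G$, and are unions of gaps. The edges of $G$ outside the stretches belong to the first traps, to the parts of their key trees outside $\mathcal{V}$, or to the replacement of $\mathcal{V}$. There are $\lesssim P^2$ of each kind.

By Proposition \ref{BundleProp}(iv), all but $\lesssim P^2$ edges of the stretches lie in $\lesssim P$ subpaths containing no marker. Those shorter than $4R$ contribute $\lesssim P^2$ edges. Each of the others is periodic, and we extend it to a maximal periodic subpath of its stretch. The distinct paths so obtained are the runs. This gives (i), and (ii) follows from Lemma \ref{PeriodLem}(i).

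We prove (iii) first in $G_1$. By maximality, a run $\rho$ can be extended periodically only past an end which is a leaf of a key tree. In that case $\rho$ contains the pad at this leaf. The extension begins by ascending towards the root. Since the key ends in a marker, it ascends fewer than $R$ edges, and so does not reach the root. It may then turn at a branch vertex $z$ and descend along another key $c$.

We claim that it descends fewer than $R$ edges of $c$. Otherwise $c$ is longer than $R$, because $z$ is not the root. By (\ref{KeyEqn}), $c$ without its last letter is then a periodic path sharing at least $2P$ consecutive edges with the extension. By Lemma \ref{PeriodLem}(i), these two paths read the same letter on arriving at $z$. But one arrives from above and the other from below, contradicting the fact that $G_1$ is folded.

The extension may next reach the leaf of $c$ and enter its pad. It cannot cross the whole pad. If it did, the two pads would lie in opposite directions on one periodic path. Exactly one of them would be positive, although they belong to the same key tree. So the extension has fewer than $3R$ edges.

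Finally, every vertex of this extension which lies in the key tree is at distance less than $R$ from a leaf or a branch vertex. The edges at such vertices do not belong to $\mathcal{V}$, and neither do the edges of the pad. The maximal extension is therefore the same in $G$ as in $G_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{WindProp}]
We may assume $G$ is connected. Let $T$ be the Cayley tree of $F$, on which $F$ acts on the left. Let $T_0$ be the subtree spanned by the words labelling paths in $G$ from the initial vertex of $\omega$, and let $H_0$ be the subgroup of those labelling closed paths. As $G$ is folded, $T_0$ is its universal cover and $H_0\backslash T_0=G$. We have $w\notin H_0$. Let $E=H_0\cup H_0w$, the set of lifts of the endpoints of $\omega$.

Every lift $\rho\subseteq T_0$ of a run lies on a unique periodic line $A_\rho$ of $T$. By Proposition \ref{RunProp}(iii), $A_\rho\cap T_0$ is a segment extending $\rho$ by fewer than $3R$ edges at each end. Distinct lifts $\rho,\rho'$, of the same run or of different runs, share fewer than $2P$ edges. Their lines are distinct, for otherwise $\rho'\subseteq A_\rho\cap T_0$ would have length less than $3R+2P<4R$.

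Write $\pr_\rho$ for nearest-point projection onto $A_\rho$. Let $Z_\rho$ be the set of vertices of $A_\rho$ within distance $4R$ of an end of $\rho$. We claim that
\begin{equation}\label{ProjEqn}
\pr_\rho(E)\subseteq Z_\rho,\qquad \pr_\rho(A_{\rho'})\subseteq Z_\rho\quad(\rho'\neq\rho).
\end{equation}
The interior vertices of $\rho$ have degree two in $T_0$. Hence every other vertex of $T_0$ projects to a vertex of $A_\rho\cap T_0$ outside the interior of $\rho$, and so to within $3R$ of an end of $\rho$. This applies to all of $E$, and to at least one vertex of $\rho'$. By Lemma \ref{PeriodLem}(i) the distinct lines $A_\rho$ and $A_{\rho'}$ share fewer than $2P$ edges, so $\pr_\rho(A_{\rho'})$ has diameter less than $R$. This proves (\ref{ProjEqn}).

Next we choose a cycle length for each run. Let $r$ be the length of the run, and choose a multiple $\lambda_0$ of its period with $16R<\lambda_0\leq 17R$. The interval $[r-8R,r+8R]$ contains at most one multiple of $\lambda_0$. If it contains $k\lambda_0$ with $k\neq 0$, let $q$ be the least positive integer not dividing $k$. Here $|k|\leq n$, so $q=O(\log n)$ by Chebyshev's bound for the least common multiple of $1,\ldots,q-1$. Otherwise let $q=1$. Set $\lambda=q\lambda_0\lesssim P$.

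For each lift $\rho$ of this run, let $C_\rho\leq F$ be the cyclic group generated by the translation of length $\lambda$ along $A_\rho$. Distances between points of $Z_\rho$ are either at most $8R$ or within $8R$ of $r$. So none is a nonzero multiple of $\lambda$, and
\begin{equation}\label{MoveEqn}
gZ_\rho\cap Z_\rho=\emptyset\qquad\text{for }1\neq g\in C_\rho.
\end{equation}

Let $H$ be generated by $H_0$ and all the $C_\rho$. We show that $w\notin H$. Conjugation by $H_0$ permutes the $C_\rho$, so any element of $H$ can be written as $g_1\cdots g_sh$, where $h\in H_0$, $1\neq g_i\in C_{\rho_i}$ and $\rho_i\neq\rho_{i+1}$. If $s=0$ this element is not $w$. Otherwise put $x_i=g_i\cdots g_sh$, regarded as a vertex of $T$. We prove by downward induction that
\[
\pr_{\rho_i}(x_i)\notin Z_{\rho_i}.
\]
For $i=s$ this follows from (\ref{ProjEqn}) and (\ref{MoveEqn}), since $h\in E$. Suppose it holds for $i+1$. By (\ref{ProjEqn}), no point of $A_{\rho_i}$ has the same projection to $A_{\rho_{i+1}}$ as $x_{i+1}$. The geodesic from $x_{i+1}$ to $A_{\rho_i}$ therefore meets $A_{\rho_{i+1}}$, and
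\[
\pr_{\rho_i}(x_{i+1})\in\pr_{\rho_i}(A_{\rho_{i+1}})\subseteq Z_{\rho_i}.
\]
Applying $g_i$ and using (\ref{MoveEqn}) completes the induction. Now (\ref{ProjEqn}) shows that $x_1\notin E$, so $x_1\neq w$.

It follows that the image of $G$ in the folded graph $H\backslash T$ is a witness for $w$. The image of each run has at most $\lambda\lesssim P$ edges, there are $\lesssim P$ runs, and $G$ has $\lesssim P^2$ other edges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
By Propositions \ref{RunProp} and \ref{WindProp} and Lemma \ref{WitnessLem}, every word $w$ of length $n\geq 16$ satisfies
\[
D(w)\leq K^{O(1)}P^2\leq n^{2/3}\,2^{O(\sqrt{\log n})}.
\]
The bound is increasing in $n$, and shorter words are covered by enlarging the constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{LawCoroll}]
Let $\Sym(m)$ satisfy a law of length $n$. We may assume $2\leq n\leq m^2$. The law involves at most $n$ variables. Let $k=\lceil\log n\rceil$. The $2^k$ elements $vbab^{-1}v^{-1}$, where $v$ ranges over the words of length $k$ in the letters $a,b$, are a free basis of a subgroup of $F$. Indeed they are the standard generators of the fundamental group of a folded graph, namely a tree with a loop at each leaf. Substituting distinct ones for the variables gives a law for $\Sym(m)$ in $F$, of length at most $(2k+3)n$. By Theorem \ref{MainThm},
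\[
m<\mathcal{D}_F\big((2k+3)n\big)\leq n^{2/3}\,2^{O(\sqrt{\log m})},
\]
which rearranges to the stated bound.
\end{proof}

\begin{rmrk}
\normalfont
We have not determined the order of growth of $\mathcal{D}_F$, and a wide gap remains between Theorem \ref{MainThm} and the lower bound from \cite{KozTho}. We expect the exponent $1/2$ of Theorem \ref{PowerFreeThm} to be valid for all words, but have not proved this. The obstacle to repeating the argument of this section at smaller values of $P$ is that a periodic path may pass through many branch vertices of an earlier key tree. The set $Z_\rho$ then has many components, and our choice of a short cycle length is no longer available.
\end{rmrk}

\end{document}
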